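\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\DeclareMathOperator{\pn}{pn}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\In}{In}
\newcommand{\Oh}{\mathcal{O}}

\title{A Nearly Log-Squared Bound on the Page Number\\ of Upward Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A book embedding of a directed acyclic graph places the vertices on a line in topological order and distributes the edges among crossing-free pages.
How many pages an upward planar graph can require is a question going back to Nowakowski and Parker (1989).
The best published upper bound for $n$ vertices is $\Oh(n^{2/3}\log^{2/3}n)$.
We prove that every upward planar graph has a topological ordering with at most $\Oh(\log^2 n)$ pairwise crossing edges, so $\Oh(\log^2 n\log\log n)$ pages suffice.
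To this end, we describe orderings by two families of walks that traverse a visibility representation in opposite directions.
We first show that opposite walks share few edges if they follow random rules with different drifts.
We then assemble logarithmically many such rules into a single one, losing only a constant factor.
\end{abstract}

\section{Introduction}

A directed graph is \emph{upward planar} if it can be drawn in the plane without crossings so that each edge rises strictly from its tail to its head.
Given a topological ordering $<$ of a directed acyclic graph $G$, two edges \emph{cross} if they can be written as $(a,b)$ and $(a',b')$ with $a<a'<b<b'$.
A \emph{book embedding} consists of such an ordering, the \emph{spine ordering}, and a partition of the edges into \emph{pages} that contain no crossing pair.
The \emph{page number} $\pn(G)$ is the least number of pages in a book embedding of $G$.

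Without the requirement that the ordering be topological, four pages suffice for every planar graph~\cite{Yan89}.
With it, planar directed acyclic graphs may need linearly many pages~\cite{HPT99}, but the known examples are not upward planar.
Nowakowski and Parker~\cite{NP89} asked whether posets with a planar diagram have bounded page number.
Together with its extension to all upward planar graphs, this has become the central question of the area; see~\cite{DFR26} for a recent account.

In this paper, we lower the upper bound for $n$-vertex upward planar graphs from a power of $n$ to $\Oh(\log^2 n\log\log n)$.

\paragraph{Related Work.}
Constant bounds are known for directed trees~\cite{NP89,HPT99}, for upward planar $3$-trees~\cite{FFR13,NP23}, and for directed acyclic outerplanar graphs~\cite{JMU25}.
Frati, Fulek, and Ruiz-Vargas~\cite{FFR13} bound the page number of an upward planar triangulation in terms of its $4$-connected subgraphs.

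The work closest to ours is by Jungeblut, Merker, and Ueckerdt~\cite{JMU23}.
They bound the page number of a planar $st$-graph by $\Oh(w)$ and by $\Oh(h\log h)$, where $w$ and $h$ are the width and the height of its reachability poset.
From these two approaches they derive $\Oh(n^{2/3}\log^{2/3}n)$ for all upward planar graphs.
They also construct an upward planar graph that needs five pages.

We follow~\cite{JMU23} in bounding the number of pairwise crossing edges first, but we construct the ordering differently.
Coalescing forward walks with non-crossing backward duals are familiar from the discrete Brownian web~\cite{TW98,SSS17}, and coupled webs with different drifts underlie the Brownian net of Sun and Swart~\cite{SS08}.
The curve between a tree and its dual tree is used to explore planar $st$-graphs in~\cite{KMSW19}.
We borrow these pictures, but use no result from these papers.

\paragraph{Preliminaries.}
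A \emph{$k$-twist} is a set of $k$ pairwise crossing edges.
The \emph{twist number} $\tn(G)$ is the least $k$ such that some topological ordering of $G$ has no $(k+1)$-twist.
For a fixed ordering, a page assignment is a proper coloring of a circle graph whose cliques are the twists.
Davies~\cite{Dav22} proved that circle graphs with clique number $\omega\ge2$ have chromatic number $\Oh(\omega\log\omega)$.

\begin{observation}\label{obs:davies}
If $\tn(G)\le k$ with $k\ge 2$, then $\pn(G)=\Oh(k\log k)$.
\end{observation}

We also use that every upward planar graph has a \emph{visibility representation}~\cite{BT88,TT86}.
In it, the vertices are disjoint horizontal segments, called \emph{bars}, and each edge $(a,b)$ is a vertical segment that leads from the bar of $a$ up to the bar of $b$ and meets no other bar.

\paragraph{Our Results.}
Our main result bounds the twist number.

\begin{theorem}\label{main:twist}
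Every upward planar graph $G$ with $n$ vertices satisfies $\tn(G)=\Oh(\log^2 n)$.
\end{theorem}

Observation~\ref{obs:davies} turns this into a bound on the number of pages.

\begin{theorem}\label{main:page}
Every upward planar graph $G$ with $n$ vertices satisfies $\pn(G)=\Oh(\log^2 n\log\log n)$.
In particular, this bound holds for all $n$-element posets with a planar diagram.
\end{theorem}

Section~\ref{sec:walks} reduces Theorem~\ref{main:twist} to choosing signs for a set of vertical segments.
Section~\ref{sec:drift} solves a relaxation in which forward and backward walks obey different choices of signs; this is the only probabilistic step.
Sections~\ref{sec:split} and~\ref{sec:vertices} merge $\Oh(\log n)$ of these choices into one.

\section{From Walks to Spine Orderings}\label{sec:walks}

Fix a visibility representation of $G$.
We call $x$-coordinates \emph{times} and $y$-coordinates \emph{levels}, and we say that a bar is \emph{present} at the times it covers.
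After slightly extending the bars, perturbing, and rescaling monotonically, we may assume the following.
The levels $y(v)$ of the bars are distinct multiples of $10$, and the endpoints of the bars have distinct times.
Each edge is widened to a thin rectangle, its \emph{column}.
The time intervals of the columns are pairwise disjoint and contain the time of no bar endpoint.

For an edge $(a,b)$, choose $m\equiv5\pmod{10}$ between $y(a)$ and $y(b)$.
Inside its column we place three vertical segments, called \emph{switches}.
From left to right, they cover the levels
\[
 [y(a)+1,\,m+1],\qquad [m-1,\,y(b)-1],\qquad [y(a)+1,\,m+1].
\]
The first and the third belong to the \emph{group} $\Out(a)$, and the second belongs to the group $\In(b)$.
We move each end vertically by less than $1/10$ so that all ends have distinct levels.
There are at most $9n$ switches, and the following holds by construction.

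\begin{observation}\label{obs:groups}
While the bar of $v$ is present, no switch contains the level $y(v)$, only switches of $\Out(v)$ meet $(y(v),y(v)+2]$, and only switches of $\In(v)$ meet $[y(v)-2,y(v))$.
No switch outside $\Out(v)\cup\In(v)$ has an end within distance $2$ of the level $y(v)$.
\end{observation}

A \emph{signing} $\sigma$ declares each switch positive or negative.
We write $\sigma\le\sigma'$ if every switch that is positive in $\sigma$ is positive in $\sigma'$.
A \emph{forward walk} of $\sigma$ moves horizontally to the right.
When it hits a switch, it \emph{uses} it: it slides to the top end if the switch is positive and to the bottom end if it is negative, and then continues.
A \emph{backward walk} moves to the left and slides to the bottom end of a positive switch and to the top end of a negative one.
One may picture positive switches as slightly tilted like $/$ and negative ones like $\backslash$.

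A time is \emph{regular} if there is no switch at that time.
We compare the levels of walks only at regular times.
A walk may start at any regular time and at any level that is not the level of an end of a switch ahead of it.
Thus walks hit switches only in interior points, and the part of a walk between two regular times is again a walk.

\begin{observation}\label{obs:order}
Let $\pi$ be a forward walk and let $\omega$ be any walk, possibly of another signing.
\begin{enumerate}
\item[(a)] Suppose that at each switch used by both, the sign for $\pi$ is at most the sign for $\omega$.
If $\pi$ is weakly below $\omega$ at some time, then it is so at all later times.
\item[(b)] Suppose that $\omega$ is a backward walk and that the two signs agree at each switch used by both.
If $\pi$ is strictly below $\omega$ at some time, then it is so at all times, and every switch used by both is negative.
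The same holds with ``above'' and ``positive''.
\end{enumerate}
\end{observation}

\begin{proof}
A walk that does not use a switch runs above or below all of it.
So only switches used by both walks can affect their order.
For two forward walks, (a) is now immediate.
Let $\omega$ be a backward walk.
Just left of a common switch, $\pi$ is strictly below $\omega$ if the sign for $\omega$ is negative, and strictly above otherwise.
Just right of it, $\pi$ is strictly below $\omega$ if the sign for $\pi$ is negative, and strictly above otherwise.
Both claims follow.
\end{proof}

Rotating the plane by $180^\circ$ exchanges forward and backward walks and preserves signs.
We use the rotated forms of our statements without further comment.

A walk \emph{passes} the edge $(a,b)$ if it traverses the whole column of this edge, strictly between the levels $y(a)$ and $y(b)$.
A walk lying weakly between two walks that pass an edge passes it as well.
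For a forward walk $\pi$ and a backward walk $\rho$, let $\mu(\pi,\rho)$ be the largest number of pairwise vertex-disjoint edges passed by both.
If the time axis is divided into $k$ intervals and $\mu\le K$ holds on each, then $\mu\le k(K+1)$ overall, as each division point affects at most one column.

\begin{lemma}\label{lem:ordering}
Let $\sigma$ be a signing such that $\mu(\pi,\rho)\le\kappa$ for every forward walk $\pi$ and every backward walk $\rho$ of $\sigma$.
Then $\tn(G)\le4\kappa+2$.
\end{lemma}

\begin{proof}
Let $\pi_v$ be the forward walk from the left endpoint of the bar of $v$.
It first runs along this bar, and no other $\pi_u$ is ever at level $y(v)$.
We construct an ordering such that $u<v$ implies that $\pi_u$ is weakly below $\pi_v$ whenever both are defined.
Insert the vertices in the order in which their walks start.
When $\pi_v$ starts, the vertices whose walks are below it form an initial segment of the current ordering, and we insert $v$ directly after them.
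Observation~\ref{obs:order}(a) maintains the required property.
The ordering is topological because $\pi_a$ is strictly below $\pi_b$ at the column of an edge $(a,b)$.

Let $(a,b)$ be an edge, let $a<v<b$, and let $z$ be a point of the bar of $v$ at a regular time.
If the column of $(a,b)$ is right of $z$, then the forward walk from $z$ passes $(a,b)$, since it lies between $\pi_a$ and $\pi_b$.
If the column is left of $z$, then the backward walk from $z$ passes $(a,b)$, since it starts strictly between $\pi_a$ and $\pi_b$ and stays there by Observation~\ref{obs:order}(b).

Now let $e_1,\dots,e_k$ be a twist, numbered by columns from left to right.
Start a forward walk on each of the two bars at the column of $e_1$, and a backward walk on each of the two bars at the column of $e_k$.
For $1<i<k$, an endpoint of $e_1$ and an endpoint of $e_k$ lie between the endpoints of $e_i$.
So $e_i$ is passed by one of the two forward walks and by one of the two backward walks.
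The edges of a twist are vertex-disjoint, hence $k-2\le4\kappa$.
\end{proof}

\section{Walks with Different Drifts}\label{sec:drift}

Lemma~\ref{lem:ordering} asks for one signing that governs both directions.
In this section we allow two different signings.
Then the walks are able to cross, and we show that they cannot share many edges without doing so.

\begin{lemma}\label{lem:drift}
For every integer $M\ge1$ there are signings $\sigma_{-M}\le\dots\le\sigma_M$ and a number $K=\Oh(M\log(nM))$ such that $\mu(\pi,\rho)\le K$ whenever $\pi$ is a forward walk of $\sigma_i$, $\rho$ is a backward walk of $\sigma_j$, and $i\ne j$.
\end{lemma}

\begin{proof}
Give each group an independent uniform number in $[0,1]$.
In $\sigma_i$, all switches of a group are positive if its number is less than $p_i=\frac12+\frac{i}{4M}$, and negative otherwise.
Let $\varepsilon=1/(4M)$.

Fix $i<j$ and starting points $(t_0,y_0)$ for $\pi$ and $(t_1,y_1)$ for $\rho$, where $t_0<t_1$.
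Consider both walks on $[t_0,t_1]$ only, and let $E$ be the event that $\pi$ is weakly below $\rho$ throughout.
We show for all $k\ge1$ that
\begin{equation}\label{eq:tail}
 \Pr\bigl[E\text{ and }\mu(\pi,\rho)>2k\bigr]\le(1-\varepsilon/4)^k .
\end{equation}
Call a vertex \emph{exceptional} if its level is within distance $2$ of $y_0$ or $y_1$.
There are at most two such vertices.
Let $H$ be the set of edges that are passed by $\pi$ and have no exceptional endpoint.
For a head $b$ of an edge in $H$, let $t_b$ be the last time in $[t_0,t_1]$ at which the bar of $b$ is present.
We claim that $E$ implies the following.

\begin{enumerate}
\item[(A)] Let $a$ be the tail of an edge in $H$, and let $\Out(a)$ be positive in $\sigma_j$.
Then $\rho$ avoids the levels $(y(a),y(a)+2]$ while the bar of $a$ is present.
In particular, $\rho$ uses no switch of $\Out(a)$.
\item[(B)] Let $b$ be the head of an edge in $H$, let $\rho$ be below $y(b)$ at time $t_b$, and let $\In(b)$ be positive in $\sigma_j$.
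Then $\pi$ uses no switch of $\In(b)$ with negative sign, and $\Out(a)$ is negative in $\sigma_j$ for every $(a,b)\in H$.
\end{enumerate}

For (A), suppose that $\rho$ visits these levels.
By Observation~\ref{obs:groups}, it remains there as it moves left, down to the first time $t$ in $[t_0,t_1]$ at which the bar of $a$ is present.
The walk $\pi$ passes an edge leaving $a$ and cannot jump over the bar, so it is above $y(a)$ at time $t$.
By $E$, its level at time $t$ lies in $(y(a),y(a)+2]$.
But this level is $y_0$ or is that of an end of a switch left of the bar of $a$.
Both are impossible.

For (B), the same reasoning shows that $\rho$ is below $y(b)-2$ at time $t_b$.
It stays so while the bar of $b$ is present, because only a negative switch of $\In(b)$ could take it higher.
Suppose $\pi$ slides to the bottom of a switch of $\In(b)$.
By $E$, the walk $\rho$ hits this switch too.
It then slides to the bottom and is strictly below $\pi$ just left of the switch, contradicting $E$.
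Next let $(a,b)\in H$.
By $E$, the walk $\rho$ passes $(a,b)$.
It either slides to the bottom of the middle switch of this column or runs below that switch.
Hence it then uses the left switch or runs below it.
By (A), the group $\Out(a)$ cannot be positive in $\sigma_j$.

To prove~\eqref{eq:tail}, condition on $\pi$, that is, on the $\sigma_i$-signs of the groups that $\pi$ uses.
This determines $H$, and the groups remain independent.
A group that $\pi$ uses with negative sign is positive in $\sigma_j$ with probability $(p_j-p_i)/(1-p_i)\ge\varepsilon$.
Any other group is positive in $\sigma_j$ with probability at least $1/4$.
Now follow $\rho$ from right to left, revealing $\sigma_j$-signs when they are needed.
Along the way we perform the following \emph{tests}, each of which reveals one or two previously unrevealed groups.
\begin{itemize}
\item When $\rho$ hits a switch of an unrevealed group $\Out(a)$, where $a$ is the tail of an edge in $H$, we test $\Out(a)$.
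\item Suppose $\rho$ reaches time $t_b$ below $y(b)$, where $b$ is the head of an edge in $H$.
If $\pi$ uses $\In(b)$ with negative sign, we test $\In(b)$.
Otherwise, if $\Out(a)$ is unrevealed for some $(a,b)\in H$, we test $\In(b)$ together with one such $\Out(a)$.
\end{itemize}
Given everything revealed before, a test shows only positive signs with probability at least $\varepsilon/4$.
By (A) and (B), this outcome excludes $E$.
Thus the probability that $E$ holds and at least $k$ tests are performed is at most $(1-\varepsilon/4)^k$.

If $\rho$ passes $(a,b)\in H$, then it is below $y(b)$ at time $t_b$.
So either $\In(b)$ is tested at that time, or $\Out(a)$ was revealed before, which happens only in a test.
Hence the vertices with a tested group and the exceptional vertices cover all edges passed by both walks.
With fewer than $k$ tests, there are at most $2k$ such vertices.
This proves~\eqref{eq:tail}.

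Reflection in a vertical line exchanges forward and backward walks.
Reflection in a horizontal line exchanges above and below, as well as $\Out$ and $\In$.
Both preserve the form of our construction and reverse all signs, so $\sigma_i$ takes the role of $\sigma_{-i}$.
Therefore~\eqref{eq:tail} holds for all $i\ne j$, and also with ``above'' in place of ``below'' in $E$.

The events in question depend only on the positions of the two starting points relative to each other and to $\Oh(n)$ fixed times and levels.
So there are $\Oh(M^2n^4)$ of them, and for some $k=\Oh(M\log(nM))$, with probability at least $1/2$ none occurs.
Fix such an outcome.
For $i<j$, Observation~\ref{obs:order}(a) divides the common time of any $\pi$ and $\rho$ into an initial interval on which $\pi$ is above $\rho$ and a final interval on which it is weakly below.
The case $i>j$ is symmetric.
Hence $K=2(2k+1)$ suffices.
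\end{proof}

\section{Splitting a Zone}\label{sec:split}

We now build one signing from those of Lemma~\ref{lem:drift}.
We draw walks one at a time and permanently fix the signs of the switches they use.
A drawn walk is called a \emph{track}.
It carries a \emph{label} $i$, which changes at most once along the track, and every switch it uses has the sign given by the current $\sigma_i$.

A \emph{zone} $Z$ consists of the open time interval $I$ between two switches, its \emph{end switches}, and of two \emph{walls} on $I$, a forward walk $\alpha$ and a backward walk $\beta$.
We require the following.
\begin{itemize}
\item One wall is strictly below the other.
We call $Z$ \emph{negative} if $\alpha$ is the lower wall and \emph{positive} otherwise.
The walls may use common switches.
\item Each end switch contains the levels that the two walls have next to it.
\item Each wall is a concatenation of parts of tracks, its \emph{runs}.
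Consecutive runs meet at a switch that the wall uses.
\item The \emph{inner} switches, those lying strictly between the walls, have no sign yet.
\end{itemize}
A point is \emph{inside} $Z$ if it lies strictly between the walls at a regular time in $I$.
A new track \emph{joins} an existing walk of the same direction when it first hits a switch used by that walk.
The track ends there, and as a walk it continues along the existing one.
By convention, forward walks in $Z$ join at the right end switch at the latest, and backward walks at the left one.

\begin{lemma}\label{lem:split}
Let $Z$ be a negative zone whose walls have only labels greater than $c+2$.
Let $r$, the \emph{pivot}, be an inner switch or a switch used by $\alpha$ within $I$.
Then new tracks can be drawn that divide $Z$ into zones, its \emph{children}, with the following properties.
\begin{enumerate}
\item[(i)] All new labels lie in $\{c-2,\dots,c+2\}$.
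A new forward track and a new backward track never have the same label at the same time.
\item[(ii)] Each new forward track joins $\alpha$, directly or via one other new track.
The forward wall of a child consists of at most two new runs and a possibly empty part of $\alpha$.
The same holds for backward tracks, backward walls, and $\beta$.
\item[(iii)] If $\alpha$ uses $r$, then no child has parts of $\alpha$ from both sides of $r$ in its wall.
\item[(iv)] If $Z$ has $N\ge1$ inner switches, then for some inner pivot every child has at most $3N/4$ inner switches.
\end{enumerate}
\end{lemma}

\begin{proof}
Every new track is drawn in a region between two existing curves, and all switches strictly between these curves are unsigned.
The track signs those it hits according to its label.
If it hits a signed switch before joining, then this switch is used by a bounding walk of the opposite direction.
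By Observation~\ref{obs:order}(b), the switch is negative if the forward one of the two walks is the lower one, and positive otherwise.
Since the $\sigma_i$ increase with $i$, this sign agrees with the label of the new track if the following rule is obeyed.
\begin{enumerate}
\item[$(*)$] Next to a bounding walk of the opposite direction, the new track has the smaller label if the forward walk is the lower of the two, and the larger label otherwise.
\end{enumerate}
Tracks will start on the side of a switch, \emph{slightly} above or below an existing walk.
By this we mean an offset less than a third of the distance between any two distinct levels of switch ends or earlier starting points.

\emph{The cut.}
If $r$ is inner, choose a point on its left side at a generic level.
From it, draw a forward track $\gamma$ until it joins $\alpha$ and a backward track $\delta$ until it joins $\beta$, both with label $c$.
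This obeys $(*)$.
If $\alpha$ uses $r$, let $\gamma$ be the part of $\alpha$ from $r$ on, and start $\delta$ on the left side of $r$, slightly above $\alpha$.
In both cases we continue $\gamma$ along $\alpha$ and $\delta$ along $\beta$.
Together they form the \emph{cut} of $r$, which traverses $Z$ from left to right.
The remaining tracks are labeled as follows, where the time of $r$ itself counts as right of $r$.
\begin{center}
\begin{tabular}{llcc}
 & & left of $r$ & right of $r$\\\hline
above the cut & forward & $c+1$ & $c-2$\\
 & backward & $c+2$ & $c-1$\\\hline
below the cut & forward & $c-1$ & $c+2$\\
 & backward & $c-2$ & $c+1$\\\hline
\end{tabular}
\end{center}

\emph{Above the cut.}
Let $\rho_0=\beta$.
For $k=1,2,\dots$, let $s_k$ be the switch at which $\rho_{k-1}$ and $\delta$ join.
Start a forward track $\tau_k$ on the right side of $s_k$, slightly above $\delta$.
It runs between $\rho_{k-1}$ and the cut until it joins $\gamma$ at a switch $s'_k$.
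This happens at the latest at the switch where $\rho_{k-1}$ starts.
If $s'_k=r$, we stop.
Otherwise, start a backward track $\rho_k$ on the left side of $s'_k$, slightly above $\gamma$.
It runs between $\tau_k$ and the cut until it joins $\delta$, at the latest at $s_k$.

Rule $(*)$ is obeyed.
The label of $\tau_k$ is smaller than that of $\rho_{k-1}$ and, left of $r$, larger than the label $c$ of $\delta$.
The label of $\rho_k$ is larger than that of $\tau_k$ and, right of $r$, smaller than the labels of $\gamma$ and $\alpha$.

The process terminates.
Indeed, $\tau_{k+1}$ is always at its starting level or at the level of a switch end.
By the choice of offsets, none of these levels lies between $\gamma$ and the starting point of $\rho_k$.
So $\tau_{k+1}$ joins $\gamma$ strictly left of $s'_k$.

Each step creates two zones.
The first is negative and has the walls $\rho_{k-1}$ and $\tau_k$, the latter continued along $\gamma$.
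It extends from $s_k$ to the start of $\rho_{k-1}$.
The second is positive and has the walls $\tau_k$ and $\rho_k$, the latter continued along $\delta$.
It extends from $s_k$ to $s'_k$.
In the last step, its backward wall is just a part of $\delta$.
These zones fill the region above the cut.

\emph{Below the cut.}
Let $\bar\tau_0=\alpha$.
If $\bar\tau_{k-1}$ and $\gamma$ join at $r$, then $\bar\tau_{k-1}$ and $\delta$ bound a last, negative zone, and we stop.
Otherwise, start a backward track $\bar\rho_k$ on the left side of the switch where they join, slightly below $\gamma$.
It runs between $\bar\tau_{k-1}$ and the cut until it joins $\delta$.
On the right side of the switch where this happens, start a forward track $\bar\tau_k$ slightly below $\delta$.
It runs between $\bar\rho_k$ and the cut until it joins $\gamma$.

The label of $\bar\rho_k$ is smaller than that of $\bar\tau_{k-1}$ and, right of $r$, larger than the label $c$ of $\gamma$.
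The label of $\bar\tau_k$ is larger than that of $\bar\rho_k$ and, left of $r$, smaller than the labels of $\delta$ and $\beta$.
So $(*)$ holds.
The process terminates as before.
Each step creates a negative zone between $\bar\tau_{k-1}$ and the continued $\bar\rho_k$, and a positive zone between $\bar\rho_k$ and the continued $\bar\tau_k$.

Properties (i) and (ii) can be read off the construction.
If $\alpha$ uses $r$, then the only zone below the cut contains the part of $\alpha$ left of $r$, while the zones above the cut contain only parts right of $r$.
This is (iii).

\emph{A balanced pivot.}
Consider the cuts of all inner switches.
They consist of walks of one signing, which extends the existing signs by $\sigma_c$.
No two inner switches $r,r'$ both lie strictly below the cut of the other.
To see this, let $r$ be left of $r'$, and let $r'$ be below the cut of $r$.
Then the backward walk from $r'$ stays below the forward walk through $r$ by Observation~\ref{obs:order}(b), so it does not run above $r$.

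Suppose $k\ge1$ inner switches each have more than $3N/4$ inner switches strictly below their cut.
Counting pairs gives $3kN/4<\binom k2+k(N-k)$, and thus $k<N/2$.
The same holds with ``above''.
Hence some cut has at most $3N/4$ inner switches on either side.
Every child lies on one side of the cut, which proves (iv).
\end{proof}

By rotation, Lemma~\ref{lem:split} also applies to pivots used by $\beta$, with $\beta$ in place of $\alpha$ in (iii).
By reflection in a horizontal line, it applies to positive zones whose walls have only labels less than $c-2$.

\section{Bound in Terms of the Number of Vertices}\label{sec:vertices}

In this section we apply Lemma~\ref{lem:split} recursively and analyze the resulting signing.
The recursion has logarithmic depth, but we show that only a constant number of applications of Lemma~\ref{lem:drift} is needed for any pair of walks.

The root zone has two horizontal walls with label $0$, one below and one above the representation.
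Its end switches are two tall auxiliary switches left and right of the representation, and we consider only times between them.
A zone without inner switches is a leaf.
Any other zone, of depth $d\ge0$, is split with
\[
 c=-(5d+3)\ \text{ if it is negative},\qquad c=5d+3\ \text{ if it is positive}.
\]
The new labels have absolute values in $[5d+1,5d+5]$, while the labels of the walls have absolute value at most $5d$.
So Lemma~\ref{lem:split} applies.

If $d\equiv1\pmod3$ and $\alpha$ has at least two runs, the pivot is a switch between two runs that divides the runs of $\alpha$ as evenly as possible.
If $d\equiv2\pmod3$ and $\beta$ has at least two runs, we do the same with $\beta$.
In all other cases we take the pivot from (iv).

The number of inner switches drops by a factor of $3/4$ at least every third step, so the depth $D$ of the recursion is $\Oh(\log n)$.
We use Lemma~\ref{lem:drift} with an $M=\Oh(\log n)$ that exceeds $5D+5$.
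This gives $K=\Oh(\log^2n)$.
By (ii), a split adds at most two runs to a wall.
By (iii), every third split turns $k$ runs into at most $\lceil k/2\rceil+2$.
Hence every wall has at most $14$ runs.

In the end, all switches in columns are signed.
Call this signing $\sigma$.
From now on, walks are walks of $\sigma$ unless stated otherwise.
A sufficiently small vertical shift of a starting point preserves the switches that a walk uses and loses no passed edge.
When bounding $\mu$, we may thus assume that the given walks start on no track.

\begin{observation}\label{obs:confined}
A forward walk that starts inside a zone $Z$ stays inside until it joins $\alpha$.
A forward walk that does not start inside $Z$ is never inside $Z$.
The same holds for backward walks and $\beta$.
\end{observation}

\begin{proof}
By Observation~\ref{obs:order}, a forward walk crosses neither wall, and it cannot leave $\alpha$ once it is on it.
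If it is still inside at the right end switch, then it hits this switch, as does $\alpha$.
It cannot enter at the left end switch, since it either misses this switch or leaves it at one of its ends.
\end{proof}

\begin{observation}\label{obs:tracks}
Let $Z$ be a zone.
Let a forward walk $\pi$ and a backward walk $\rho$ each start on a wall of $Z$ or on a track drawn when splitting $Z$, and in the direction of that wall or track.
Then $\mu(\pi,\rho)=\Oh(K)$ on the time interval of $Z$.
\end{observation}

\begin{proof}
By (ii), each walk consists of at most $16$ parts of tracks, all drawn in $Z$ or its ancestors.
So there are $\Oh(1)$ time intervals on which both labels are constant.
We may ignore the walls of the root, which pass no edge.
On every other interval the two labels differ.
This follows from their absolute values if the tracks were drawn at different depths, and from (i) otherwise.
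Now apply Lemma~\ref{lem:drift} to each interval.
\end{proof}

A walk starting deep inside a zone may follow tracks of many depths.
The next lemma handles all of them by a comparison with a single walk.

\begin{lemma}\label{lem:wall}
If a forward walk $\pi$ starts inside a zone $Z$ with backward wall $\beta$, then $\mu(\pi,\beta)=\Oh(K)$ on the time interval of $Z$.
\end{lemma}

\begin{proof}
By symmetry, let $Z$ be negative.
Let $d$ be its depth and $z$ the starting point of $\pi$.
Starting from $Z_0=Z$, descend to the child containing $z$ as long as this child is negative.
This gives negative zones $Z_0,\dots,Z_\ell$.
If $Z_\ell$ is a leaf, let $\pi^*=\pi$.
Otherwise $z$ is inside a positive child of $Z_\ell$, and we let $\pi^*$ start vertically above $z$ on the forward wall of this child.
In both cases $\pi^*$ is weakly above $\pi$ and below $\beta$.

Let $q=-(5d+1)$.
We claim that every switch that $\pi^*$ uses before joining $\alpha$ has a sign at most its sign in $\sigma_q$.
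While $\pi^*$ is inside a leaf $Z_\ell$, it uses only switches of the backward wall above it.
These are negative by Observation~\ref{obs:order}(b).
Apart from this, (ii) shows that $\pi^*$ runs along forward tracks drawn in $Z_\ell,\dots,Z_0$ until it joins $\alpha$.
These zones are negative, so the labels of these tracks are at most $q$.
This proves the claim.

Let $\pi^\circ$ be the forward walk of $\sigma_q$ with the same starting point as $\pi^*$.
By the claim and Observation~\ref{obs:order}(a), it is weakly above $\pi^*$ until $\pi^*$ joins $\alpha$.
By the same observation it stays weakly below $\beta$, whose labels all exceed $q$.
Until $\pi^*$ joins $\alpha$, every edge passed by $\pi$ and $\beta$ is therefore passed by $\pi^\circ$.
Lemma~\ref{lem:drift}, applied to the $\Oh(1)$ parts of $\beta$ with constant label, gives $\mu(\pi^\circ,\beta)=\Oh(K)$.

Afterwards $\pi$ coincides with $\alpha$, as it lies between $\alpha$ and $\pi^*$.
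Observation~\ref{obs:tracks} gives $\mu(\alpha,\beta)=\Oh(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:twist}]
By Lemma~\ref{lem:ordering}, it suffices to show $\mu(\pi,\rho)=\Oh(K)$ for every forward walk $\pi$ and every backward walk $\rho$ of $\sigma$.
We may assume that both start inside the root zone and that $\pi$ starts left of $\rho$.
Let $Z$ be the deepest zone inside which both start.
Only the times between the two starting points matter, and these belong to the time interval of $Z$.

First let $Z$ be a leaf, say a negative one of depth $d$.
Before joining $\alpha$, the walk $\pi$ uses only negative switches of $\beta$, so up to there it is a walk of $\sigma_{-5d-1}$.
Likewise, $\rho$ is a walk of $\sigma_{-5d-2}$ until it joins $\beta$.
Thus there are again $\Oh(1)$ time intervals on which the two walks have constant and distinct labels, and Lemma~\ref{lem:drift} applies.

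Otherwise, $\pi$ and $\rho$ start inside different children $Z_1$ and $Z_2$ of $Z$.
Let $\pi_1$ be the forward walk that starts at the same time as $\pi$ on the forward wall of $Z_1$.
By Observation~\ref{obs:confined}, the walk $\pi$ is inside $Z_1$ until it coincides with $\pi_1$, whereas $\rho$ is never inside $Z_1$.
So while $\pi$ is inside $Z_1$, a wall of $Z_1$ lies weakly between $\pi$ and $\rho$.
An edge passed by $\pi$ and $\rho$ during this time is therefore passed by $\pi_1$ or by the backward wall of $Z_1$.
Lemma~\ref{lem:wall} bounds the second case, and we obtain
\[
 \mu(\pi,\rho)\le\mu(\pi_1,\rho)+\Oh(K).
\]
Let $\rho_1$ be the backward walk that starts at the same time as $\rho$ on the backward wall of $Z_2$.
Since $\pi_1$ does not start inside $Z_2$, the rotated argument gives
\[
 \mu(\pi_1,\rho)\le\mu(\pi_1,\rho_1)+\Oh(K).
\]
Finally, $\mu(\pi_1,\rho_1)=\Oh(K)$ by Observation~\ref{obs:tracks}.
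As $K=\Oh(\log^2n)$, the theorem follows.
\end{proof}

\section{Conclusions}

We have shown that upward planar graphs and planar posets have twist number $\Oh(\log^2n)$ and page number $\Oh(\log^2n\log\log n)$.
We prove no lower bound, so this paper neither determines the exact order of growth nor decides the boundedness question of Nowakowski and Parker.

The two logarithms in Theorem~\ref{main:twist} have separate origins.
One is the depth of the recursion, which forces consecutive drifts to be $\Oh(1/\log n)$ apart.
The other comes from the union bound in Lemma~\ref{lem:drift}.
The remaining steps lose only a constant factor.
Hence any better value of $K$ in Lemma~\ref{lem:drift} for $M=\Theta(\log n)$ carries over directly to the twist number.
For instance, $K=\Oh(M+\log n)$ would give twist number $\Oh(\log n)$.
The additional factor $\log\log n$ in Theorem~\ref{main:page} is due solely to Observation~\ref{obs:davies}.

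\begin{thebibliography}{99}\small
\bibitem{DFR26} G.~Da Lozzo, F.~Frati, and I.~Rutter. Upward book embeddings of partitioned digraphs. In \emph{Proc.\ SoCG}, 2026. arXiv:2603.17128.
\bibitem{Dav22} J.~Davies. Improved bounds for colouring circle graphs. \emph{Proc.\ Amer.\ Math.\ Soc.}, 150, 2022. arXiv:2107.03585.
\bibitem{BT88} G.~Di Battista and R.~Tamassia. Algorithms for plane representations of acyclic digraphs. \emph{Theoret.\ Comput.\ Sci.}, 61, 1988.
\bibitem{FFR13} F.~Frati, R.~Fulek, and A.~J.~Ruiz-Vargas. On the page number of upward planar directed acyclic graphs. \emph{J.\ Graph Algorithms Appl.}, 17, 2013.
\bibitem{HPT99} L.~S.~Heath, S.~V.~Pemmaraju, and A.~N.~Trenk. Stack and queue layouts of directed acyclic graphs: Part~I. \emph{SIAM J.\ Comput.}, 28, 1999.
\bibitem{JMU23} P.~Jungeblut, L.~Merker, and T.~Ueckerdt. A sublinear bound on the page number of upward planar graphs. \emph{SIAM J.\ Discrete Math.}, 37, 2023. arXiv:2107.05227.
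\bibitem{JMU25} P.~Jungeblut, L.~Merker, and T.~Ueckerdt. Directed acyclic outerplanar graphs have constant stack number. \emph{TheoretiCS}, 4, 2025.
\bibitem{KMSW19} R.~Kenyon, J.~Miller, S.~Sheffield, and D.~B.~Wilson. Bipolar orientations on planar maps and SLE$_{12}$. \emph{Ann.\ Probab.}, 47, 2019.
\bibitem{NP23} M.~N\"ollenburg and S.~Pupyrev. On families of planar DAGs with constant stack number. In \emph{Proc.\ Graph Drawing}, 2023.
\bibitem{NP89} R.~Nowakowski and A.~Parker. Ordered sets, pagenumbers and planarity. \emph{Order}, 6, 1989.
\bibitem{SSS17} E.~Schertzer, R.~Sun, and J.~M.~Swart. The Brownian web, the Brownian net, and their universality. arXiv:1506.00724.
\bibitem{SS08} R.~Sun and J.~M.~Swart. The Brownian net. \emph{Ann.\ Probab.}, 36, 2008.
\bibitem{TT86} R.~Tamassia and I.~G.~Tollis. A unified approach to visibility representations of planar graphs. \emph{Discrete Comput.\ Geom.}, 1, 1986.
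\bibitem{TW98} B.~T\'oth and W.~Werner. The true self-repelling motion. \emph{Probab.\ Theory Related Fields}, 111, 1998.
\bibitem{Yan89} M.~Yannakakis. Embedding planar graphs in four pages. \emph{J.\ Comput.\ System Sci.}, 38, 1989.
\end{thebibliography}

\end{document}
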